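# The Hasse Principle and Real Approximation for Anti-Solvable and Quasisimple Stabilizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N$ be a finite group built by successive extensions from quasisimple groups, finitely many proper covers being excluded. We prove that, in any extension of the absolute Galois group of a number field by $N$, arbitrary sections at the real places come from a global section. This gives the Hasse principle and real approximation for homogeneous spaces with stabilizer $N$, whatever the Galois action. In particular it settles both questions for all stabilizers without abelian composition factors.

For groups of Lie type, we exhibit one class of parabolic subgroups, with Levi factor of type $A$, in which every involutory automorphism has a fixed point. This reduces the problem to monomial groups of prime degree, which we treat by Poitou–Tate duality.

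## 1. Introduction

Call a finite quasisimple group *standard* if it is simple, or a double cover $2.A_n$, or a quotient of a simply connected quasisimple group of Lie type. Only finitely many quasisimple groups are not standard. Call a finite group *admissible* if it has a subnormal series with standard quasisimple factors. Our splitting theorem (Theorem 1.4) has the following consequence.

**Theorem 1.1.** *Let $K$ be a number field, and $X$ a homogeneous space of a semisimple simply connected $K$-group with finite admissible geometric stabilizers. If $X(K_v)\neq\emptyset$ for every real place $v$, then $X(K)$ is non-empty and dense in $\prod_{v\mid\infty}X(K_v)$.*

Every *anti-solvable* group, i.e. every finite group without abelian composition factors, is admissible. Solvable factors can be allowed at the top. Write $N^{(\infty)}$ for the last term of the derived series of $N$.

**Corollary 1.2.** *Let $N$ be a finite group scheme over a number field $K$ such that $N(\bar K)^{(\infty)}$ is admissible. Then $H^1(K,N)\to\prod_{v\text{ real}}H^1(K_v,N)$ is surjective.*

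**Rational points and finite stabilizers.** Let $X$ be a homogeneous space of a semisimple simply connected group, and put $X(K_\Omega)=\prod_vX(K_v)$. We consider two questions.

- (HP) Does $X(K_\Omega)^{\operatorname{Br}_{ur}X}\neq\emptyset$ imply $X(K)\neq\emptyset$?
- (RA) If $X(K)\ne\emptyset$, is $X(K)$ dense in $\prod_{v\mid\infty}X(K_v)$?

The first is part of Colliot-Thélène's conjecture on rationally connected varieties. The second is the problem of *real approximation*, studied for finite stabilizers by Harari, Linh and Lucchini Arteche [HLL]. Both are open for general finite stabilizers. Question (HP) has been answered positively for the following stabilizers, among others:

- connected or abelian groups, by Borovoi [Bor96];
- finite groups that are supersolvable with respect to the outer Galois action, by Harpaz and Wittenberg [HW];
- all finite solvable groups, by Demeio [Dem];
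- certain groups built from $A_5$ and symmetric groups, by Boughattas and Neftin [BN];
- anti-solvable groups all of whose composition factors $S$ are *aut-split*, meaning that $\operatorname{Aut}S\to\operatorname{Out}S$ has a section, by Lucchini Arteche [LA].

The last result is the closest to ours. It holds over every perfect field, and Lucchini Arteche observes that it fails over $\mathbb R$ for $A_6$. Infinitely many simple groups are not aut-split [LMM], for instance $\mathrm{PSL}_2(q)$ for $q$ an odd square. For iterated extensions of such groups, (HP) and (RA) have to be handled together. Indeed, the real behaviour chosen in one layer decides whether the next layer is obstructed.

Combining our theorem with Demeio's, we obtain a statement that covers, for example, all almost simple groups and all groups $\mathrm{GL}_n(q)$.

**Corollary 1.3.** *Question (HP) has a positive answer if the geometric stabilizer $N$ is finite and $N^{(\infty)}$ is admissible.*

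All three statements are deduced from the following one.

**Theorem 1.4 (Main Theorem).** *Let $K$ be a number field, and let*
$$1\to N\to E\to\Gamma_K\to1$$
*be an extension of profinite groups with $N$ finite and admissible. For each real place $v$, let $s_v:\Gamma_v\to E$ be a section over $\Gamma_v$. Then there is a continuous section $s:\Gamma_K\to E$ such that $s|_{\Gamma_v}$ is $N$-conjugate to $s_v$ for every real $v$.*

The existence of $s$ is an analogue for finite groups of the neutrality theorem of Douai and Borovoi for semisimple groups [Bor93]. Some covers must be excluded, since the theorem is false for $6.A_6$ (Remark 8.2). We prove no approximation at finite places, and our sections need not have large image. In particular we obtain nothing on the inverse Galois problem.

**The method.** We adapt the pattern of Harder's arguments for semisimple groups [Har]. One passes to the normalizer of a torus, and chooses the permutation part of a section so that the remaining abelian obstruction vanishes. Our tori are finite, so their local $H^2$ cannot always be made to vanish and the obstruction has to be computed. In degree $2$ there is also a class of Grunwald–Wang type to control. Related supplements in almost simple groups are constructed in [CLN].

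**Outline of the paper and strategy of the proof of Theorem 1.4.** Section 2 fixes notation, and Section 3 collects formal reductions. Section 4 treats split extensions with solvable kernel.

Section 5 contains the arithmetic part of the proof, which concerns monomial groups of prime degree. In Section 6 we deduce the theorem for $\mathrm{SL}_n(q)$ and $\mathrm{SU}_n(q)$ by induction on $n$.

In Section 7 we place all complex conjugations in the normalizer of a single parabolic subgroup, and so reduce every group of Lie type to type $A$. Section 8 deals with the remaining groups and concludes.

We use the classification of finite simple groups. Demeio's theorem enters only in Proposition 4.1 and Corollary 1.3. It is not needed for Theorems 1.1 and 1.4 when $K$ is totally imaginary.

## 2. Notation and terminology

### 2.1. Arithmetic

**Number fields.** We write $\Gamma=\Gamma_K$ for the absolute Galois group of a number field $K$. For each place $v$ we fix decomposition and inertia groups $I_v\subset\Gamma_v\subset\Gamma$. All cochains and sections are continuous.

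**Duality.** For a finite $\Gamma$-module $M$, let $M^D=\operatorname{Hom}(M,\bar K^*)$, and let $Ш^i(M)\subset H^i(K,M)$ be the subgroup of locally trivial classes. We use the following facts [Mil, Ch. I, §§2, 4, 9].

- **(D1)** For finite $v$, the group $H^2(K_v,M)$ is functorially isomorphic to the group of coinvariants $M(-1)_{\Gamma_v}$.
- **(D2)** The map $H^i(K,M)\to\bigoplus_{v\text{ real}}H^i(K_v,M)$ is surjective for $i=1,2$ and bijective for $i=3$.
- **(D3)** There is a perfect pairing $Ш^2(M)\times Ш^1(M^D)\to\mathbb Q/\mathbb Z$. For cocycles $o,y$ it is given by $\sum_v\operatorname{inv}_v(a_v\cup y-h)$, where $o|_{\Gamma_v}=\partial a_v$ and $o\cup y=\partial h$.

By Chebotarev's theorem, a class in $Ш^1(M)$ is inflated from any finite quotient of $\Gamma$ through which the action factors. It vanishes on the cyclic subgroups of that quotient.

### 2.2. Groups

**Flexible extensions.** Let $E$ be an extension of $\Gamma$ by a finite group $N$. A *real datum* is a family $(s_v)$ of sections over the groups $\Gamma_v$, $v$ real. A section $s$ *realizes* it if $s|_{\Gamma_v}$ is $N$-conjugate to $s_v$ for all real $v$.

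We call $E$ *flexible* if every real datum is realized. For totally imaginary $K$, this means that $E$ splits. We call the group $N$ *flexible* if every extension by $N$, over every number field, is flexible. By (D2), a split extension with abelian kernel is flexible.

**Twisted products.** Let $\Gamma$ act on a finite group $H$, let $A\subset H$ be a stable central subgroup, and let $\beta\in Z^2(\Gamma,A)$ be normalized. We write $H_\beta$ for $H\times\Gamma$ with the group law
$$(g,\sigma)(h,\tau)=(g\cdot\sigma(h)\cdot\beta(\sigma,\tau),\ \sigma\tau).$$

**Groups of Lie type.** Let $\mathbf G$ be a pinned, simple, simply connected algebraic group over $\bar{\mathbb F}_p$, with adjoint group $\mathbf G_{ad}$. We identify algebraic groups with their groups of points. Let $\Delta$ be the group generated by the standard Frobenius and the graph automorphisms, special isogenies included.

Let $F\in\Delta$ be a Steinberg endomorphism with $\mathbf G^F$ quasisimple. By Steinberg's theorem [GLS, §2.5], both $\mathbf G^F$ and its simple quotient have automorphism group
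$$\mathbf G_{ad}^F\rtimes\Phi,\qquad \Phi=C_\Delta(F)/\langle F\rangle.$$

**Standard covers.** For a non-abelian simple group $S$, let $\hat S$ be the largest standard quasisimple group with simple quotient $S$. The list of exceptional isomorphisms shows that the other standard covers of $S$ are quotients of $\hat S$. Every automorphism of $S$ lifts uniquely to $\hat S$.

## 3. Reductions

The following lemma gathers the operations that preserve flexibility.

**Lemma 3.1.** *An extension $E$ of $\Gamma$ by $N$ is flexible in each of the following cases.*

1. *There is $N'\subset N$, normal in $E$, such that $E/N'$ is flexible and the pullback of $E\to E/N'$ along every section of $E/N'$ is flexible.*
2. *The group $E$ acts continuously on a finite set $Y$, the group $N$ is transitive on $Y$, every involution of $E$ has a fixed point, and a point stabilizer $E_y$ is a flexible extension.*
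3. *The group $N$ is a direct product of flexible groups $N_i$ that are permuted by $E$.*
4. *We have $N=L/Z$ with $L$ flexible and $Z$ central, and the action of $E$ on $N$ lifts to an action on $L$ extending the conjugation action of $N$ on $L$.*

*Proof.* Fix a real datum $(s_v)$.

(1) Choose a section $\bar s$ of $E/N'$ realizing the image of the datum. After conjugation by elements of $N$, each $s_v$ lifts $\bar s|_{\Gamma_v}$. The $s_v$ then form a real datum of the pullback.

(2) By transitivity, $E_y$ surjects onto $\Gamma$ and each $s_v$ is $N$-conjugate to a section with values in $E_y$.

(3) By (1) we may assume that the factors are permuted transitively. Let $K_i$ be the fixed field of the stabilizer of $i$ in $\Gamma$. Then $E_i=\operatorname{Stab}_E(i)/\prod_{j\ne i}N_j$ is an extension of $\Gamma_{K_i}$ by $N_i$.

The non-abelian Shapiro lemma [Sti] identifies conjugacy classes of sections of $E$ with those of $E_1$. Over $\Gamma_v$ it identifies them with families of classes of local sections of $E_1$, indexed by the places of $K_1$ above $v$. These identifications are compatible with restriction, and $E_1$ is flexible.

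(4) Call *lift* of $E$ an extension $\tilde E$ by $L$ with $\tilde E/Z=E$ that induces the given action on $L$. Choose representatives $e_\sigma\in E$, and elements $f(\sigma,\tau)\in L$ above $e_\sigma e_\tau e_{\sigma\tau}^{-1}$. Consider the law
$$(x,\sigma)(y,\tau)=(x\cdot{}^{e_\sigma}y\cdot f(\sigma,\tau),\ \sigma\tau).$$
Its failure to be associative is a $3$-cocycle with values in $Z$, and changing $f$ changes this cocycle by an arbitrary coboundary. Thus a class in $H^3(K,Z)$ is the obstruction to the existence of a lift, and two lifts differ by a class in $H^2(K,Z)$. The same holds locally.

For real $v$, the section $s_v$ provides the local lift $L\rtimes\Gamma_v$. By (D2) for $i=3$ and $i=2$, there is a lift $\tilde E$ restricting to all of these. The real datum lifts to $\tilde E$, which is flexible. ∎

## 4. Split extensions with solvable kernel

We use the following theorem of Demeio [Dem, Theorem 1.1]: *if $X$ is a homogeneous space of a semisimple simply connected group over $K$ with finite solvable stabilizers, then $X(K)$ is dense in $X(K_\Omega)^{\operatorname{Br}_{ur}X}$.* We claim no novelty for the next consequence, on whose subject see [HLL], but we give a proof.

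**Proposition 4.1.** *A split extension of $\Gamma$ by a finite solvable group is flexible.*

*Proof.* We may assume that $K$ has a real place. Write $E=N\rtimes\Gamma$, embed the $K$-group $N$ in some $\mathrm{SL}_d$, and let $X=\mathrm{SL}_d/N$, with base point $x_0$. For $k\supset K$, the $\mathrm{SL}_d(k)$-orbits on $X(k)$ correspond to $H^1(k,N)$.

It suffices to show that every $\alpha\in\operatorname{Br}_{ur}X$ with $\alpha(x_0)=0$ vanishes on $X(K_v)$ for real $v$. Demeio's theorem then applies to any family of local points equal to $x_0$ at the non-real places.

The variety $\mathrm{SL}_{d,\bar K}$ has constant units and trivial Picard and Brauer groups. Hence $\operatorname{Br}X=H^2(E,\bar K^*)$, and evaluation at a point is pullback along the corresponding section. Lift $\alpha$ to $H^2(E,\mu_m)$ for some $m$. Since $\alpha(x_0)=0$, the corresponding extension of $E$ has the form $\tilde N\rtimes\Gamma$, where $\tilde N$ is a central extension of $N$ by $\mu_m$. Then $\alpha$ vanishes on a local cocycle exactly when that cocycle lifts to $\tilde N$.

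Let $c$ generate $\Gamma_v$. A cocycle on $\Gamma_v$ is given by $g\in N$ with $g\,c(g)=1$. Choose a lift $\tilde g\in\tilde N$. We show that $\tilde g\,c(\tilde g)=1$.

Let $e=|\tilde N|$. The class $\alpha$ vanishes on $X(K_{v'})$ for almost all $v'$. By Chebotarev's theorem, we may choose such a $v'\nmid e$ at which $\tilde N$ is unramified and a Frobenius $\sigma$ acts on $\tilde N$ and on $\mu_e$ as $c$ does. The residue cardinality $Q$ of $v'$ satisfies $Q\equiv-1 \bmod e$.

The tame quotient of $\Gamma_{v'}$ has generators $\sigma,\tau$ with $\sigma\tau\sigma^{-1}=\tau^Q$. So $\sigma\mapsto1$, $\tau\mapsto g$ defines a cocycle. It lifts to $\tilde N$, and the lift is tame. If it sends $\tau$ to $\zeta\tilde g$ with $\zeta\in\mu_m$, the tame relation gives $c(\zeta\tilde g)=(\zeta\tilde g)^{-1}$. As $c(\zeta)=\zeta^{-1}$, we get $c(\tilde g)=\tilde g^{-1}$. ∎

## 5. Monomial extensions of prime degree

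Let $A$ be a finite $\Gamma$-module that is cyclic as a group, written additively. Let $z\in A$ satisfy $2z=0$, and let $r$ be a prime. On $A\wr S_r=A^r\rtimes S_r$ define the homomorphism
$$\det(a,\pi)=\sum_i a_i+\operatorname{sgn}(\pi)z,\qquad \operatorname{sgn}(\pi)\in\mathbb Z/2 .$$
We let $\Gamma$ act through $A$, and embed $A$ diagonally. For a normalized $\beta\in Z^2(\Gamma,A)$ and $u\in C^1(\Gamma,A)$ with $\partial u+r\beta=0$, set
$$E(A,z,\beta,u)=\{(g,\sigma)\in(A\wr S_r)_\beta:\ \det g=u_\sigma\}.$$
This is an extension of $\Gamma$ by $N=\ker(\det)$. The aim of this section is to prove:

**Proposition 5.1.** *The extension $E=E(A,z,\beta,u)$ is flexible if one of the following holds:*

- *$r$ is odd;*
- *$|A|\not\equiv2\bmod4$;*
- *$z=0$ and $\beta$ takes values in $2A$.*

### 5.1. The obstruction class

For a homomorphism $w:\Gamma\to S_r$, let $E_w\subset E$ consist of the elements $((a,w(\sigma)),\sigma)$. It is an extension of $\Gamma$ by
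$$T_w=\Big\{a\in A^r:\sum_i a_i=0\Big\},$$
on which $\Gamma$ acts through both $A$ and $w$. Put $u_w=u-\operatorname{sgn}(w)z$, and choose a cochain $a$ with values in $A^r$ and coordinate sum $u_w$. The class of $E_w$ is
$$o(w)=[\partial a+\beta]\in H^2(K,T_w).$$
We use the same notation locally.

A real datum gives homomorphisms $w_v:\Gamma_v\to S_r$ with $o(w_v)=0$. By (D2) and the surjectivity of $N\to S_r$, it suffices to find $w$ such that
$$o(w)=0\quad\text{and}\quad w|_{\Gamma_v}\text{ is conjugate to }w_v\text{ for all real }v.\tag{5.1}$$

The cochain $ra-(u_w,\dots,u_w)$ takes values in $T_w$ and has coboundary $r(\partial a+\beta)$. So $o(w)$ is killed by $r$, and we may replace $A,z,\beta,u$ by their $r$-primary components. **From now on $A$ is a non-trivial $r$-group.**

Let $\bar u$ be the reduction of $u$ modulo $rA$. Let $K_1/K$ be a finite Galois extension containing $\mu_{|A|}$ through which $\beta$, $u$ and the action on $A$ factor.

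**Lemma 5.2.** *Let $v$ be a finite place unramified in $K_1$. If $w(I_v)$ has order prime to $r$, then $o(w)$ vanishes at $v$.*

*Proof.* The cochain $u_w|_{\Gamma_v}$ factors through $\Gamma_v/I_v$, because $z=0$ for odd $r$ and $w$ is unramified for $r=2$. The sum map $(A^r)^{I_v}\to A$ is onto. We can therefore choose $a$ on $\Gamma_v/I_v$ with values in $(A^r)^{I_v}$. Then $o(w)|_{\Gamma_v}$ comes from $H^2(\hat{\mathbb Z},T_w^{I_v})=0$. ∎

### 5.2. Proof for odd $r$

Here $z=0$. We index the coordinates by $\mathbb F_r$, and define
$$\lambda:T_w\to A/r,\qquad \lambda(a)=\sum_i i\,a_i .$$

**Lemma 5.3.** *For every finite $v$ there is $w_v:\Gamma_v\to S_r$ with $o(w_v)=0$.*

*Proof.* Let $\chi$ be the character by which $\Gamma_v$ acts on $A(-1)$. If $\chi\not\equiv1\bmod r$, take $w_v$ trivial. Then $H^2(K_v,T_{w_v})=0$ by (D1).

Suppose that $\chi\equiv1\bmod r$ and $\mu_r\not\subset K_v$. Let $w_v$ be the action on the $r$-th roots of a uniformizer. Its image is $\mathbb F_r\rtimes C$ with $1\neq C\subset\mathbb F_r^*$. The coinvariants of $T_{w_v}(-1)/r$ under the translations form a line, detected by $\lambda$, and $C$ acts non-trivially on this line. Again $H^2(K_v,T_{w_v})=0$.

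Suppose finally that $\chi\equiv1\bmod r$ and $\mu_r\subset K_v$. Then $A/r\cong\mathbb F_r$ is a trivial $\Gamma_v$-module. As $\dim H^1(K_v,\mathbb F_r)\geq2$, there is a non-zero $\varepsilon\in H^1(K_v,\mathbb F_r)$ with $\varepsilon\cup\bar u=0$. Let $w_v(\sigma)$ be translation by $\varepsilon(\sigma)$.

Let $\zeta$ be a primitive $r$-th root of unity. The module $T_{w_v}(-1)$ is a quotient of $\mathbb Z_r[\zeta]$, on which an element $\sigma$ with $\varepsilon(\sigma)=1$ acts by $\chi(\sigma)\zeta$. Since $r$ is odd, $\chi(\sigma)\zeta-1$ is a uniformizer, so the coinvariants have order at most $r$. The map $\lambda$ is equivariant and onto, hence induces an isomorphism on $H^2$ by (D1).

Take for $a_\sigma$ the vector with $u_\sigma$ in position $0$ and zeros elsewhere. As $\sum_i i=0$ in $\mathbb F_r$, we find $\lambda(o(w_v))=\varepsilon\cup\bar u=0$. ∎

*Choice of $w$.* Let $\Sigma$ consist of the archimedean places, the places above $r$, and the places ramified in $K_1$. For finite $v\in\Sigma$ take $w_v$ from Lemma 5.3. For each conjugacy class of $S_r$, add to $\Sigma$ a new place that splits completely in $K_1$, and let $w_v$ be unramified with Frobenius in that class. By Lemma 5.2, $o(w_v)=0$ at these places too. Fix one more place $v_0\notin\Sigma$ that splits completely in $K_1$.

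For $v\in\Sigma$, choose a monic separable $f_v\in K_v[x]$ of degree $r$ whose roots are permuted according to $w_v$. By strong approximation away from $v_0$, choose
$$f=x^r+c_1x^{r-1}+\dots+c_r\in K[x]$$
close to all the $f_v$ and integral outside $\Sigma\cup\{v_0\}$.

We can arrange that $f$ is not of the form $(x+t)^r$ modulo any $v\notin\Sigma\cup\{v_0\}$. To do so, first choose $c_1,c_2$ with $D=2rc_2-(r-1)c_1^2\neq0$. Only places dividing $D$ can then be at fault. At these finitely many places we impose $c_r\not\equiv(c_1/r)^r$, which is possible since $r\geq3$.

Let $w$ be the action of $\Gamma$ on the roots of $f$. By Krasner's lemma it has the prescribed restrictions at $\Sigma$. Thus $w(\Gamma_{K_1})$ meets every conjugacy class of $S_r$, and so equals $S_r$.

The class $o(w)$ vanishes at $\Sigma$ by construction. It vanishes at $v_0$ because $\beta$ and $u$ vanish on $\Gamma_{v_0}$. At any other place, inertia is intransitive on the roots, so $w(I_v)$ has order prime to $r$ and Lemma 5.2 applies. Hence $o(w)\in Ш^2(T_w)$.

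*Vanishing of $Ш^2(T_w)$.* The dual module is $J=(A^D)^r/A^D$. The action factors through the quotient $\Theta\times S_r$ of $\Gamma$, where $\Theta\subset\operatorname{Aut}(A^D)$ is cyclic. A class in $Ш^1(J)$ vanishes on $\Theta$, so it comes from $H^1(S_r,J^\Theta)$.

Put $A_0=(A^D)^\Theta$. Then $J^\Theta=A_0^r/A_0$, and Shapiro's lemma gives an exact sequence
$$H^1(S_{r-1},A_0)\to H^1(S_r,J^\Theta)\to H^2(S_r,A_0).$$
The outer terms vanish, because the abelianization and Schur multiplier of a symmetric group are $2$-groups. By (D3), $o(w)=0$. This proves (5.1). ∎

### 5.3. Proof for $r=2$

If $|A|=2$, the hypothesis gives $\beta=0$ and $z=0$. Then $N$ is abelian and $\sigma\mapsto((u_\sigma,0),\sigma)$ is a section, so $E$ is flexible. Assume now that $|A|\geq4$, so that $z\in A[2]\subset2A$.

We view $w$ and $\bar u$ as elements of $H^1(K,\mathbb Z/2)$. Let $K'$ be the quadratic étale algebra defined by $\bar u$. Put
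$$T=\{(a,-a):a\in A\},\qquad \bar N=N/2T,\qquad \bar E=E/2T .$$
The group $\bar N$ is a Klein four-group. An element $\sigma\in\Gamma$ interchanges its two elements outside $T/2T$ exactly when $\bar u(\sigma)\neq0$. Hence $\bar N$ is induced from $K'$, and
$$H^1(K,\bar N)=K'^*/K'^{*2},\qquad H^2(K,\bar N)=\operatorname{Br}(K')[2].$$
Let $\kappa\in H^1(K,\mathbb Z/2)$ describe the action on $A(-1)/4$.

**Lemma 5.4.** *Let $v$ be finite.*

1. *If $w_v\neq\kappa_v$ is induced by a section of $\bar E$ over $\Gamma_v$, then $o(w_v)=0$.*
2. *Some $w_v\neq\kappa_v$ satisfies $o(w_v)=0$. If $\bar u_v=0$, all of them do.*

*Proof.* (1) Some element of $\Gamma_v$ acts on $T_{w_v}(-1)$ by an integer $\equiv-1\bmod4$. By (D1), the map $H^2(K_v,T_{w_v})\to H^2(K_v,T/2T)$ is an isomorphism. The image of $o(w_v)$ is zero by assumption.

(2) Taking $a=(u_w,0)$ and reducing the second coordinate modulo $2$, we see that this image is $\bar\beta+w_v\cup\bar u$. If $\bar u_v\ne0$, it vanishes for half of the elements $w_v$ of $H^1(K_v,\mathbb Z/2)$. That group has order at least $4$, so one of these differs from $\kappa_v$.

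If $\bar u_v=0$, write $u=2b$ on $\Gamma_v$. Then $\beta+\partial b$ takes values in $A[2]\subset2A$. So $\bar\beta_v=0$, and the image vanishes for every $w_v$. In both cases we conclude by (1). ∎

*Choice of $w$.* Fix a real datum. By Lemma 5.4, $\bar E$ splits at every place. By the Albert–Brauer–Hasse–Noether theorem it has a section $\bar s_0$. Enlarge $K_1$ so that the cochain defining $\bar s_0$ factors through $\operatorname{Gal}(K_1/K)$, and put
$$\mathcal D=\operatorname{Hom}(\operatorname{Gal}(K_1/K),\mathbb Z/2).$$

Let $\Sigma$ consist of the archimedean places, the places above $2$, and the places ramified in $K_1$. For finite $v\in\Sigma$, choose a local section $s_v$ of $E$ with $w_v\neq\kappa_v$.

For each $d\in\mathcal D\setminus\{0,\bar u\}$, add to $\Sigma$ a new place $v_d$ at which $d$ is non-trivial and $\bar u$ is trivial. By Lemma 5.4(2), we may choose there a local section whose permutation part is ramified.

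Twist $\bar s_0$ by an element of $K'^*$ to obtain a section $\bar s$ of $\bar E$ such that:

- for $v\in\Sigma$, the restriction $\bar s|_{\Gamma_v}$ is conjugate to the image of $s_v$;
- $\bar s$ is unramified at every $v\notin\Sigma$ that is inert in $K'$.

The first condition is met by weak approximation. The second asks for even valuation at the inert places outside $\Sigma$. It is empty if $K'$ is split. Otherwise every ray class of $K'$ contains infinitely many primes split over $K$. We can therefore trade inert prime factors for split ones without changing the local square classes at $\Sigma$.

Let $w$ be the permutation part of $\bar s$. The class $o(w)$ vanishes at $\Sigma$. Outside $\Sigma$ it vanishes by Lemma 5.2 where $w$ is unramified, and by Lemma 5.4(1) where $w$ is ramified. Thus $o(w)\in Ш^2(T_w)$.

*The dual group.* Let $J=T_w^D$, and let $\iota:\mathbb Z/2\to J$ be the inclusion. We claim that
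$$Ш^1(J)\subset\{0,\iota\bar u\}.$$

The group $\Gamma$ acts on $J$ through an abelian group $\Theta$, and on $J[4]$ through $w+\kappa\neq0$. Pick $\gamma\in\Theta$ acting by an integer $\equiv-1\bmod4$. A class in $Ш^1(J)$ is represented by a cocycle $y$ on $\Theta$ with $y(\gamma)=0$. For all $\sigma\in\Theta$ we have
$$(\gamma-1)y(\sigma)=(\sigma-1)y(\gamma)=0,$$
so $y$ takes values in $J[2]$. Hence $y=\iota d$ with $d\in\mathcal D+\langle w\rangle$. The cocycle $\iota(w+\kappa)$ is the coboundary of an element of order $4$, and $\kappa\in\mathcal D$. We may therefore assume $d\in\mathcal D$.

If $w_v\neq\kappa_v$, an element of $J$ whose coboundary on $\Gamma_v$ takes values in $J[2]$ must lie in $J[4]$. So the kernel of $\iota$ on $H^1(K_v,\mathbb Z/2)$ is $\{0,w_v+\kappa_v\}$. Suppose that $d\notin\{0,\bar u\}$. At $v_d$, the character $d$ is non-trivial and unramified, while $w+\kappa$ is ramified. Then $\iota d$ is non-zero at $v_d$, a contradiction. The claim follows.

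*The pairing.* The section $\bar s$ trivializes $o(w)$ modulo $2T$. Using this trivialization to define $h$ in (D3), we get
$$\langle o(w),\iota\bar u\rangle=\sum_v\operatorname{inv}_v(t_v\cup\bar u)$$
whenever $\iota\bar u\in Ш^1(J)$. Here $t_v\in H^1(K_v,T/2T)$ is the difference between $\bar s|_{\Gamma_v}$ and the image of a chosen local section of $E_w$.

If $v$ splits in $K'$, then $\bar u_v=0$. If $v\in\Sigma$, then $\bar s|_{\Gamma_v}$ lifts to a conjugate of $s_v$, and we may take $t_v=0$. If $v\notin\Sigma$ is inert, then $\bar s|_{\Gamma_v}$ is unramified. It lifts because $\hat{\mathbb Z}$ is free, and again we may take $t_v=0$.

So $o(w)$ is orthogonal to $Ш^1(J)$, and $o(w)=0$. This completes the proof of Proposition 5.1. ∎

## 6. Special linear and unitary groups

In this section we prove:

**Proposition 6.1.** *The groups $\mathrm{SL}_n(q)$ and $\mathrm{SU}_n(q)$ are flexible for all $n\geq1$ and all $q$.*

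Assume $n\geq2$. Let $L$ be one of these groups and $H\supset L$ the corresponding general linear or unitary group. In the unitary case, we use a Hermitian form $h$ for which the standard basis is orthonormal. Let $A$ be the group of scalars of $H$, which is also the image of the determinant. It is cyclic of order $q-1$ or $q+1$.

We have
$$\operatorname{Aut}L=(H/A)\rtimes\Phi,$$
where $\Phi$ is generated by the entrywise field automorphisms and, in the linear case with $n\geq3$, the inverse transpose. This remains true for the solvable groups $\mathrm{SL}_2(2)$, $\mathrm{SL}_2(3)$ and $\mathrm{SU}_3(2)$.

For $n=2$ the two families coincide, and we make the following choice. If $q\not\equiv3\bmod4$, we use the linear model. If $q\equiv3\bmod4$, we use the unitary model, with $\Phi$ the group of field automorphisms of odd order. In this way $|A|\not\equiv2\bmod4$ when $n=2$.

Let $V$ be the natural module. For $m\mid n$, let $Y_m$ be the set of unordered decompositions of $V$ into subspaces of dimension $m$, pairwise orthogonal in the unitary case. The group $L$ is transitive on $Y_m$. The group $\operatorname{Aut}L$ acts on $Y_m$, the inverse transpose sending a decomposition to its dual.

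**Lemma 6.2.** *Every $\theta\in\operatorname{Aut}L$ with $\theta^2=1$ has a fixed point in $Y_m$.*

*Proof.* We first take $m=1$.

*Collineations.* Suppose that $H$ is linear and that $\theta$ is induced by a semilinear map $g$ with $g^2$ scalar. Then $V$ is a module over the algebra generated by $g$ and the scalars. This algebra is either a quotient of a polynomial ring or a simple algebra, so $V$ is a direct sum of cyclic modules. Each summand is a line or a plane $\langle x\rangle\oplus\langle gx\rangle$. This gives a fixed point.

*Polarities.* Suppose that $H$ is linear and that $\theta$ reverses inclusions of subspaces. Then $\theta$ is orthogonality with respect to a non-degenerate reflexive sesquilinear form. The space $V$ is an orthogonal sum of non-degenerate lines and hyperbolic planes, so it has a basis with monomial Gram matrix. The corresponding decomposition is fixed.

*The unitary case.* Here $\theta$ is induced by a linear or conjugate-linear isometry $g$ with $g^2$ scalar. It is enough to find a non-isotropic $x$ with $gx\in\langle x\rangle$ or $gx\perp x$. We can then split off $\langle x,gx\rangle$ and argue by induction.

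If $g$ is linear, Hilbert's Theorem 90 gives a scalar $\mu\neq 0$ such that $h'(x,y)=h(\mu gx,y)$ is Hermitian. Any $x$ with $h'(x,x)=0\neq h(x,x)$ will do. Suppose that there is none, and take an $h'$-orthonormal basis $(e_i)$. For $i\neq j$, the vector $e_i+\xi e_j$ is $h'$-isotropic for each of the $q+1$ solutions of $\xi^{q+1}=-1$. Hence
$$h(e_i,e_i)-h(e_j,e_j)+\operatorname{Tr}(\xi\,h(e_j,e_i))=0$$
for all these $\xi$. An affine $\mathbb F_q$-line in $\mathbb F_{q^2}$ has only $q$ points, so $h$ is proportional to $h'$. Thus $g$ is scalar and any non-isotropic $x$ will do.

If $g$ is conjugate-linear, rescale it so that $g^2=1$. Its fixed vectors form an $\mathbb F_q$-structure $V_0$ on $V$. If $V_0$ contains a non-isotropic vector, we are done. Otherwise the bilinear form $h(x,gy)$ is alternating on $V_0$, hence on $V$. Then $gx\perp x$ for all $x$.

*General $m$.* It now suffices to show that a permutation of $n$ letters that is a product of $k$ disjoint transpositions preserves a partition into blocks of size $m$. Write $k=jm+k_0$ with $0\leq k_0<m$. Use $jm$ transpositions to form $j$ pairs of interchanged blocks. If at most one block remains, we are done. Otherwise distribute the other $k_0\leq2\lfloor m/2\rfloor$ transpositions between two blocks, and fill all remaining positions with fixed letters. ∎

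*Proof of Proposition 6.1.* We argue by induction on $n$, the case $n=1$ being trivial. Let $E$ be an extension of $\Gamma$ by $L$. The outer action gives a homomorphism $\Gamma\to\Phi$, and hence an action of $\Gamma$ on $H$.

Choose normalized representatives $e_\sigma\in E$, and $h_\sigma\in H$ such that $e_\sigma$ acts on $L$ by $x\mapsto h_\sigma\sigma(x)h_\sigma^{-1}$. Write $e_\sigma e_\tau=\ell_{\sigma,\tau}e_{\sigma\tau}$. Comparing the actions of the two sides, we find $\beta(\sigma,\tau)\in A$ with
$$h_\sigma\,\sigma(h_\tau)\,\beta(\sigma,\tau)=\ell_{\sigma,\tau}\,h_{\sigma\tau}.$$
Associativity in $E$ shows that $\beta$ is a cocycle. Put $u_\sigma=\det h_\sigma$. The map $xe_\sigma\mapsto(xh_\sigma,\sigma)$ gives an identification
$$E=\{(g,\sigma)\in H_\beta:\det g=u_\sigma\}.$$

Let $r$ be an odd prime factor of $n$ if there is one, and let $r=2$ otherwise. Put $m=n/r$, and let $E'$ be the stabilizer in $E$ of the standard point of $Y_m$. By Lemmas 6.2 and 3.1(2), it suffices to show that $E'$ is flexible.

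The group $E'$ has the normal subgroup $\mathrm{SL}_m(q)^r$ or $\mathrm{SU}_m(q)^r$, whose factors it permutes. Taking determinants of blocks identifies the quotient with the monomial extension
$$E(A,(-1)^m,\beta^m,u)$$
of degree $r$, in multiplicative notation.

If $r=2$, then either $m$ is even, or $n=2$ and $|A|\not\equiv2\bmod4$. So Proposition 5.1 applies in every case. We conclude by the induction hypothesis and Lemma 3.1(1) and (3). ∎

## 7. Involutions and parabolic subgroups

We now treat all groups of Lie type, with the notation of Section 2.2.

**Theorem 7.1.** *Every quasisimple group $L=\mathbf G^F$ is flexible.*

Let $J$ be the set of nodes $\alpha$ of the Dynkin diagram whose fundamental weight $\varpi_\alpha$ is not in the root lattice. In Bourbaki's numbering:

| Type | $J$ |
|---|---|
| $A_n$ | all nodes |
| $B_n$ | $n$ |
| $C_n$ | the odd $i$ |
| $D_n$ | $n-1$, $n$, and the odd $i\leq n-2$ |
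| $E_6$ | $1,3,5,6$ |
| $E_7$ | $2,5,7$ |
| $E_8,F_4,G_2$ | none |

For type $B_2=C_2$ with $p=2$ we set $J=\emptyset$ instead. In all cases $J$ is stable under $\Delta$, and its connected components are of type $A$. Such subdiagrams also govern almost commuting pairs in compact Lie groups [BFM].

Let $\mathbf P=\mathbf U\rtimes\mathbf M$ be the standard parabolic subgroup whose Levi factor has simple roots $J$.

### 7.1. A fixed point for every involution

**Proposition 7.2.** *Every $\theta\in\operatorname{Aut}L$ with $\theta^2=1$ normalizes an $L$-conjugate of $\mathbf P$.*

*Proof.* It suffices to find a parabolic subgroup stable under $\theta$ and $F$ whose type is contained in $J$. The unique parabolic subgroup of type $J$ containing it is then stable too, and is $L$-conjugate to $\mathbf P$ by Lang's theorem.

If $p=2$, the number of $F$-stable Borel subgroups is odd, so $\theta$ fixes one of them.

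Let $p$ be odd. We work in $\mathbf G_{ad}$, and represent $\theta$ by an element of $\mathbf G_{ad}^F\rtimes C_\Delta(F)$. Multiplying by a power of $F$, we may assume that $\theta^2=F$ or $\theta^2=1$. In the first case $\theta$ is a Steinberg endomorphism. It stabilizes a Borel subgroup, which is then $F$-stable.

In the second case $\theta$ is a semisimple algebraic automorphism commuting with $F$. The identity component $\mathbf K$ of its fixed group is reductive and $F$-stable, and its Lie algebra consists of the $\theta$-fixed vectors. Choose an $F$-stable maximal torus $\mathbf T_1$ in an $F$-stable Borel subgroup of $\mathbf K$. The centralizer $\mathbf T$ of $\mathbf T_1$ is a maximal torus of $\mathbf G_{ad}$, stable under $\theta$ and $F$. For these facts see [Ste, §§7–8] and [Ric, §5].

*Step 1: a stable parabolic subgroup.* On
$$\mathfrak a=X_*(\mathbf T_1)\otimes\mathbb R=(X_*(\mathbf T)\otimes\mathbb R)^\theta,$$
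the map $F$ is a positive multiple of a map $F_0$ of finite order. It preserves an open Weyl chamber of $\mathbf K$. By averaging, this chamber meets $\mathfrak a^{F_0}$.

Choose $\lambda$ in the intersection such that every root of $\mathbf G_{ad}$ vanishing at $\lambda$ vanishes on all of $\mathfrak a^{F_0}$. The roots that are non-negative at $\lambda$ define a parabolic subgroup $\mathbf Q$ stable under $\theta$ and $F$. Let $\Psi$ be the set of roots vanishing at $\lambda$.

*Step 2: the Levi factor.* Let $\alpha\in\Psi$, with root vector $e_\alpha$. The vector $e_\alpha+\theta e_\alpha$ lies in $\operatorname{Lie}\mathbf K$ and has $\mathbf T_1$-weight $\alpha|_{\mathbf T_1}$. This weight is non-zero, because $\mathbf T$ is the centralizer of $\mathbf T_1$. It is not a root of $\mathbf K$, because it vanishes at $\lambda$. Hence
$$\theta\alpha=\alpha,\qquad\theta e_\alpha=-e_\alpha\qquad(\alpha\in\Psi).\tag{7.1}$$
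If $\alpha,\alpha'$ were adjacent simple roots of $\Psi$, then $\theta$ would fix $[e_\alpha,e_{\alpha'}]=\pm e_{\alpha+\alpha'}$, contrary to (7.1). So $\Psi$ is a sum of systems of type $A_1$.

Choose a Borel subgroup $\mathbf B$ with $\mathbf T\subset\mathbf B\subset\mathbf Q$. It is $\theta$-stable by (7.1). The positive roots of $\Psi$ are simple for $\mathbf B$, and they give the type of $\mathbf Q$. Let $\alpha$ be one of them.

As $\alpha$ vanishes on $\mathfrak a^{F_0}$, the sum of its $F_0$-translates vanishes on $\mathfrak a$. These translates are positive multiples of roots of $\Psi$. The positive roots of $\Psi$ are $\theta$-invariant and linearly independent, so they remain independent on $\mathfrak a$. Therefore some power $F^j$ sends the root subgroup of $\alpha$ to that of $-\alpha$.

We then have $F^j(\mathbf B)=w\mathbf Bw^{-1}$, with $w\in W(\Psi)$ and $w\alpha=-\alpha$. In particular, the diagram automorphisms induced by $F^j$ and $\theta$ both fix the node of $\alpha$.

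*Step 3: this node lies in $J$.* Suppose that its fundamental weight $\varpi$ lies in the root lattice. Let $\mathbf V$ be the irreducible $\mathbf G_{ad}$-module of highest weight $\varpi$. It is defined over $\mathbb F_p$. The graph automorphisms fixing the node act on it, normalized so as to fix a highest weight vector of the pinning. Thus $\theta$ acts on $\mathbf V$ as a linear involution, commuting with the semilinear action of $F^j$.

The map $F^j$ carries the weight line $\mathbf V_\varpi$, which is stable under $\mathbf B$, to the line stable under $F^j(\mathbf B)$. The latter is $\mathbf V_{w\varpi}=\mathbf V_{\varpi-\alpha}$. So $\theta$ acts on these two lines by the same sign. However, $\mathbf V_{\varpi-\alpha}=e_{-\alpha}\mathbf V_\varpi$, so (7.1) forces the signs to be opposite. This contradiction shows that the type of $\mathbf Q$ is contained in $J$. ∎

### 7.2. Proof of Theorem 7.1

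Let $E$ be an extension of $\Gamma$ by $L$, with conjugation action $\rho:E\to\operatorname{Aut}L$. We use the subscript $ad$ for images in $\mathbf G_{ad}$. By Proposition 7.2 and Lemma 3.1(2), it suffices to treat
$$E_P=\rho^{-1}(\mathbf P_{ad}^F\rtimes\Phi),$$
which is an extension by $\mathbf P^F$. We have $E_P=\mathbf U^F\rtimes E_M$, where $E_M=\rho^{-1}(\mathbf M_{ad}^F\rtimes\Phi)$.

Let $\mathbf M'$ be the derived group of $\mathbf M$, and let $\mathbf C=\mathbf M/\mathbf M'$. By Lang's theorem, $\mathbf M^F/\mathbf M'^F=\mathbf C^F$. The characters of $\mathbf C$ are spanned by the $\varpi_\alpha$ with $\alpha\notin J$, and these are trivial on the centre of $\mathbf G$. So $\mathbf M\to\mathbf C$ factors through $\mathbf M_{ad}$.

It follows that $\rho$ induces a homomorphism
$$E_M/\mathbf M'^F\to\mathbf C^F\rtimes\Phi$$
that is the identity on $\mathbf C^F$. Hence $E_M/\mathbf M'^F$ is a split extension with abelian kernel, and so it is flexible.

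The group $\mathbf M'$ is simply connected with components of type $A$. Thus $\mathbf M'^F$ is a product of special linear and special unitary groups, permuted by $E_M$. By Proposition 6.1 and Lemma 3.1(1) and (3), $E_M$ is flexible.

Finally, the pullback of $E_P\to E_M$ along any section is a split extension by the $p$-group $\mathbf U^F$. It is flexible by Proposition 4.1. Lemma 3.1(1) shows that $E_P$ is flexible. ∎

## 8. Proof of Main Theorem

We first complete the list of flexible quasisimple groups.

**Proposition 8.1.** *For every non-abelian finite simple group $S$, the group $\hat S$ is flexible.*

*Proof.* Theorem 7.1 covers the groups of Lie type, including $2.A_5=\mathrm{SL}_2(5)$ and $2.A_6=\mathrm{SL}_2(9)$. By the classification, three cases remain.

*The groups $2.A_n$, $n\geq7$.* An extension $E$ acts on $\{1,\dots,n\}$ through $\operatorname{Aut}(2.A_n)=S_n$. Write $n=n_0+2k$ with $n_0\in\{5,6\}$. Let $Y$ be the set of ordered partitions into one set of size $n_0$ and $k$ pairs. The group $A_n$ is transitive on $Y$, and every involution of $S_n$ has a fixed point.

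For $y\in Y$, the signs on the $k+1$ parts give a homomorphism $E_y\to(\mathbb Z/2)^{k+1}$. Its kernel meets $2.A_n$ in the flexible group $2.A_{n_0}$. The extension $E_y/2.A_{n_0}$ is a pullback of the sum map $(\mathbb Z/2)^{k+1}\to\mathbb Z/2$, so it is split with abelian kernel. Lemma 3.1(1) and (2) apply.

*Sporadic groups.* Here $\hat S=S$ and $|\operatorname{Out}S|\leq2$. An extension is determined by $\psi:\Gamma\to\operatorname{Out}S$, and its sections are the lifts of $\psi$ to $\operatorname{Aut}S$. Let $P$ be a Sylow $2$-subgroup of $\operatorname{Aut}S$. Since $\operatorname{Aut}S=SP$, every involution is $S$-conjugate into $P$. By Proposition 4.1, it is enough to lift $\psi$ to a $2$-subgroup of $\operatorname{Aut}S$. This is possible because $S$ is aut-split [LMM].

*The Tits group.* Again $|\operatorname{Out}S|=2$, and it is enough to lift $\psi$ to a $2$-subgroup, assuming that a real datum exists. By [ATLAS], $\operatorname{Aut}S$ has no involution outside $S$, and $S$ has a single class of maximal subgroups $\mathrm{PSL}_2(25)$. So $\psi$ is trivial at the real places, and the normalizer $R$ of such a subgroup in $\operatorname{Aut}S$ maps onto $\operatorname{Out}S$.

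The pullback of $R$ along $\psi$ is an extension by $\mathrm{PSL}_2(25)$ with a real datum. The proofs of Lemma 3.1(4) and Proposition 6.1 give it a section normalizing the diagonal torus. Thus $\psi$ lifts to the normalizer of this torus in $R$. That group has order $48$ and a normal subgroup of order $3$. Projecting onto a Sylow $2$-subgroup gives the required lift. ∎

*Proof of Theorem 1.4.* We argue by induction on $|N|$, and assume $N\neq1$. Let $N'$ be the subgroup generated by the standard quasisimple subnormal subgroups of $N$. It is non-trivial and characteristic, and $N/N'$ is admissible. By Lemma 3.1(1), it suffices to show that $N'$ is flexible.

Distinct quasisimple subnormal subgroups commute, so $N'=L/Z$ with $L=\prod_i\hat S_i$ and $Z$ central. Automorphisms of $L$ permute its factors. Hence $L$ is flexible by Proposition 8.1 and Lemma 3.1(3).

An extension by $N'$ acts on $\prod_iS_i$, and this action lifts uniquely to $L$. The map $L\to N'$ is equivariant, because two homomorphisms from a perfect group that agree modulo the centre are equal. Lemma 3.1(4) concludes the proof. ∎

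*Proof of Theorem 1.1.* Let $G$ be the acting group. Choose $\bar x\in X(\bar K)$, with stabilizer $N$, and put
$$E=\{(g,\sigma)\in G(\bar K)\rtimes\Gamma:\ g\,\sigma(\bar x)=\bar x\}.$$
This is an extension of $\Gamma$ by $N$. We use only that $E$ is flexible.

For real $v$, let $x_v\in X(K_v)$. Its $G(K_v)$-orbit is open, so we may move $x_v$ within the orbit and assume that it is algebraic over $K$. Write $x_v=h_v^{-1}\bar x$ with $h_v\in G(\bar K)$. Then $\sigma\mapsto(h_v\sigma(h_v)^{-1},\sigma)$ is a section over $\Gamma_v$.

Let $\sigma\mapsto(g_\sigma,\sigma)$ realize this real datum. The cocycle $(g_\sigma)$ is trivial in $H^1(K_v,G)$ for all real $v$. By the theorem of Kneser, Harder and Chernousov [PR, Theorem 6.6], we have $g_\sigma=h\,\sigma(h)^{-1}$ for some $h\in G(\bar K)$. So $x=h^{-1}\bar x$ is a rational point.

For each real $v$ there is $n_v\in N$ with $h^{-1}n_vh_v\in G(K_v)$. This element carries $x_v$ to $x$. As $G(K)$ is dense in $\prod_{v\mid\infty}G(K_v)$ [PR, Theorem 7.7], the theorem follows. ∎

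*Proof of Corollary 1.2.* Let $E=N(\bar K)\rtimes\Gamma$. Its quotient by $N(\bar K)^{(\infty)}$ is flexible by Proposition 4.1. Hence $E$ is flexible by Theorem 1.4 and Lemma 3.1(1). ∎

*Proof of Corollary 1.3.* Let $E$ be attached to $X$ as in the proof of Theorem 1.1. By [DLA, Corollaire 3.3], every extension of $\Gamma$ by a finite group is attached to a homogeneous space of some $\mathrm{SL}_d$. Let $X'$ be such a space for $E/N^{(\infty)}$.

The resulting embedding of $E$ in $(G\times\mathrm{SL}_d)(\bar K)\rtimes\Gamma$ defines a $K$-form $X''$ of $(G\times\mathrm{SL}_d)/N$, with maps to $X$ and $X'$. The first map is an $\mathrm{SL}_d$-torsor. It is therefore surjective on local points and induces an isomorphism of unramified Brauer groups. Hence a point of $X(K_\Omega)^{\operatorname{Br}_{ur}X}$ gives a point of $X'(K_\Omega)^{\operatorname{Br}_{ur}X'}$.

By Demeio's theorem $X'(K)\ne\emptyset$, so $E/N^{(\infty)}$ splits. As in the previous proof, $E$ is flexible. The proof of Theorem 1.1 now gives $X(K)\neq\emptyset$. ∎

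**Remark 8.2.** The quasisimple group $6.A_6$ is not flexible. Let $K=\mathbb Q(\mu_{60})$, and choose $b\in H^2(K,\mathbb Z/6)$ of order $6$ at some finite place $v\nmid30$. Let $E=(6.A_6)_\beta$, with trivial action of $\Gamma$ and $\beta$ a cocycle representing $b$.

A section would give $\rho:\Gamma\to A_6$ along which the class of $6.A_6$ pulls back to $-b$. The restriction of $\rho$ to $\Gamma_v$ is tame, and the residue cardinality of $v$ is $\equiv1\bmod60$. So $\rho(\Gamma_v)$ is abelian. Abelian subgroups of $A_6$ have prime power order, so the pullback cannot have order $6$ at $v$. Thus $E$ does not split, although $K$ has no real place.
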